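\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{statement}[theorem]{Statement}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\U}{\mathrm U}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\qj}{\mathrm j}
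\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ll}{Ll}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Jantzen filtration of queer Lie superalgebras]
{Jantzen filtration of queer Lie superalgebras:
Verma modules of exponential Loewy length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Jantzen conjecture is shown to be false for the queer Lie
superalgebra $\fq(n)$ over the complex numbers. For every large $n$
there is a Verma module such that, in every regular direction of
deformation, a single layer of its Jantzen filtration has Loewy length
greater than $2^{n/15}$. No other filtration of this module has
semi-simple layers described by inverse Kazhdan--Lusztig polynomials.
These results are deduced from an exponential lower bound for the Loewy
lengths of tensor product algebras of type $C$. The bound is obtained
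from an explicit tower of vector bundles over products of complex and
quaternionic projective spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Jantzen \cite{J} attached a filtration to each Verma module over a
complex semi-simple Lie algebra by deforming its highest weight. The
conjecture that the layers are semi-simple, with multiplicities given by
Kazhdan--Lusztig theory, was proved by Beilinson and Bernstein \cite{BB}.
It implies that the Loewy length of a Verma module is at most the number
of positive roots plus one (see \cite{I}), however large the number of
its composition factors may be.

Su and Zhang \cite{SZ1} asked whether this picture persists for the
classical Lie superalgebras. They raised two questions: is the Jantzen
filtration a Loewy filtration, and are its layers described by the
inverse Kazhdan--Lusztig polynomials? They answered both affirmatively
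for Kac modules of type I, and in \cite{SZ2} they treated the exceptional
superalgebras and $\mathfrak{osp}_{m|2}$. For $\mathfrak{gl}_{m|n}$, the
Koszul grading of Brundan, Losev and Webster \cite{BLW} shows that
Kazhdan--Lusztig theory also describes the radical layers of all integral
Verma modules.

This paper concerns the queer series $\fq(n)$. Here there is no parabolic
subalgebra with a purely even Levi factor, and the natural objects for
the two questions are the Verma modules. Their Jantzen filtration was
constructed by Gorelik \cite{G}. For half-integral weights, Brundan and
Davidson \cite{BD} related the category $\cO$ to Webster's tensor product
algebras of type $C$. Examples of Tsuchioka, recorded in \cite{BD, CKW},
show that the relevant canonical basis can have negative coefficients.
Those examples concern characters, and to our knowledge the
semi-simplicity of the Jantzen layers has remained undecided.

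We show that it fails by an exponential margin. For all large $n$, some
Verma module over $\fq(n)$ has Loewy length exponential in $n$ (Theorem
\ref{main}), whereas its Jantzen filtration has polynomially many steps
(Theorem \ref{length}). One of the Jantzen layers therefore has Loewy
length greater than $2^{n/15}$, whichever regular direction is used for
the deformation (Corollary \ref{cor}). The failure cannot be repaired by
changing the filtration, because the inverse Kazhdan--Lusztig polynomials
have degree too small to account for the Loewy length.

The proof rests on the following mechanism. We construct indecomposable
complexes of sheaves $K_1,\dots,K_d$ with endomorphisms $\sigma_l$ of
degree two, and morphisms $f_l$, $g_l$ between $K_{l-1}$ and $K_l$, such
that
\[
\sigma_{l-1}=\pm\tfrac12\, g_l\,\sigma_l^2\, f_l .
\]
Since $\sigma_d$ lies in the radical, the nonzero element $\sigma_1$ lies
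in its $2^{d-1}$-th power. Each step costs only $14$ in the rank $n$. The
complexes are direct images from real manifolds, to which the
decomposition theorem does not apply. They are indecomposable because
certain Euler classes of quaternionic origin vanish.

Several ingredients come from elsewhere. The realisation of quiver Hecke
algebras by convolution is due to Varagnolo and Vasserot \cite{VV} and
Rouquier \cite{R}. We apply their argument, as a tool, to one of the real
species of Dlab and Ringel \cite{DR}. Direct summands are detected by
intersection forms as in \cite{JMW}. The idea of prescribing such forms
through Euler classes is taken from Williamson \cite{Wi}, and the encoding
of segments by a flag follows Zelevinsky \cite{Z}. The new ingredient is
the tower of Section \ref{tower}.

The paper is arranged as follows. Section \ref{filtration} defines the
Jantzen filtration, bounds its length and states the main results.
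Section \ref{algebras} passes from $\cO$ to sheaves. The tower is
constructed in Section \ref{tower}, where the main theorem is proved. A
lemma from linear algebra used there is proved in Section \ref{technical}.

\section{Jantzen filtration of $\fq(n)$}\label{filtration}

\subsection{Category $\cO$}
Let $\fg=\fq(n)=\fn^-\oplus\fh\oplus\fn$ be the standard triangular
decomposition. We identify $\fh_{\bar0}^*$ with $\C^n$, and let $\rho_0$
be half the sum of the positive roots of $\fg_{\bar0}=\mathfrak{gl}_n$.
Put
\[
\Lambda=(\tfrac12+\Z)^n,\qquad |\lambda|=\max_i|\lambda_i|,\qquad
\hgt(\lambda)=(\lambda,\rho_0).
\]
Note that $|\hgt(\lambda)|\le n^2|\lambda|/4$. Let $\cO$ be the category
of finitely generated $\fg$-supermodules which are locally finite over
$\fn$ and semi-simple over $\fh_{\bar0}$, with weights in $\Lambda$. We
do not distinguish a module from its parity shift. The Loewy length
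$\Ll(M)$ is the least number of layers in a filtration of $M$ with
semi-simple layers.

On a weight space of weight $\lambda\in\Lambda$, the algebra $\U(\fh)$
acts through a non-degenerate Clifford superalgebra. Let $L^0(\lambda)$ be
its simple module. The Verma module
$M(\lambda)=\U(\fg)\otimes_{\U(\fh\oplus\fn)}L^0(\lambda)$ has a simple
head $L(\lambda)$, whose projective cover is denoted by $P(\lambda)$. We
use two standard facts \cite{Br, BD}. First, $P(\mu)$ has a filtration by
Verma modules $M(\lambda)$ with $[M(\lambda):L(\mu)]\ne0$. Second,
$\Ext^1_\cO(M(\lambda),M(\lambda'))=0$ unless $\lambda'>\lambda$.

\begin{lemma}\label{size}
If $[M(\lambda):L(\mu)]\ne0$, then $|\lambda|$ and $|\mu|$ differ by at
most $2n$. In particular, $\hgt(\lambda-\mu)\le2n^3$ if $|\lambda|\le3n$.
\end{lemma}

\begin{proof}
Over $\fg_{\bar0}$, the module $M(\lambda)$ is filtered by Verma modules
with highest weights $\nu$ such that $\lambda-\nu$ is a sum of distinct
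positive roots. Thus $|\lambda-\nu|\le n-1$. For one such $\nu$, the
weight $\mu+\rho_0$ is a permutation of $\nu+\rho_0$. Finally,
$|\rho_0|=(n-1)/2$.
\end{proof}

\subsection{The Jantzen filtration and its length}
Call $\gamma\in\C^n$ \emph{regular} if $\gamma_i\ne\pm\gamma_j$ for
$i\ne j$. Fix such a $\gamma$ and let $T=\C[[t]]$. Rescaling the $i$-th
Clifford generator by $\sqrt{1+t\gamma_i/\lambda_i}$ turns
$L^0(\lambda)\otimes T$ into an $\fh$-module of weight $\lambda+t\gamma$.
Let $M_T$ be the module induced from it along $\fh\oplus\fn$, and let
$M_T^\vee$ be the sum of the weight spaces of the module coinduced from it
along $\fh\oplus\fn^-$. Corresponding weight spaces of these two modules
are free over $T$ of the same finite rank. There is a unique homomorphism
$\Phi\colon M_T\to M_T^\vee$ which is the identity on the highest weight
space. It is the Shapovalov map of \cite{G}.

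The \emph{Jantzen filtration} consists of the images $M^i(\lambda)$ of
$\Phi^{-1}(t^iM_T^\vee)$ in $M(\lambda)=M_T/tM_T$. Its layers are
$M_i(\lambda)=M^i(\lambda)/M^{i+1}(\lambda)$.

\begin{theorem}\label{length}
If $|\lambda|\le3n$, then $M^i(\lambda)=0$ for all $i>4n^4$.
\end{theorem}

\begin{proof}
By \cite{Se}, for each odd $r$ there is a central element of $\U(\fg)$
which acts by $p_r(\nu)=\sum_i\nu_i^r$ on all vectors of weight $\nu$
killed by $\fn$. It acts on $M_T^\vee$ by $p_r(\lambda+t\gamma)$, because
a submodule of $M_T^\vee$ with zero highest weight space is zero.

We claim that for $\mu\ne\lambda$ the elements
$p_r(\lambda+t\gamma)-p_r(\mu+t\gamma)$ generate an ideal of $T$
containing $t^{2n}$. Suppose not, and set
\[
F(s)=\prod_i\big(1+s(\lambda_i+t\gamma_i)\big)
\big(1-s(\mu_i+t\gamma_i)\big).
\]
Taking logarithms gives $F(s)\equiv F(-s)$ modulo $t^{2n+1}$. Since $F$
has degree at most $2n$ in $t$, it follows that $F(s)=F(-s)$. The multiset
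$\{\lambda_i+t\gamma_i,\,-\mu_i-t\gamma_i\}_i$ is therefore stable under
negation. As $\gamma$ is regular and $\lambda_i\ne0$, the negative of
$\lambda_i+t\gamma_i$ can only be $-\mu_i-t\gamma_i$. So $\mu=\lambda$,
which proves the claim.

Let $Q$ be the cokernel of $\Phi$. Let $Q_h$ be the submodule generated
by the weight spaces of weights $\mu+t\gamma$ with
$\hgt(\lambda-\mu)\le h$. Then $Q_0=0$. The module $M_T^\vee/tM_T^\vee$
has the same character as $M(\lambda)$, so Lemma \ref{size} and Nakayama's
lemma give $Q_{2n^3}=Q$. For $h\ge1$, the quotient $Q_h/Q_{h-1}$ is
generated by vectors killed by $\fn$ of weights $\mu+t\gamma$ with
$\mu\ne\lambda$. By the claim it is killed by $t^{2n}$.

Thus $t^{4n^4}Q=0$, and comparing ranks shows that $\Phi$ is injective.
If $\Phi(v)\in t^iM_T^\vee$ with $i>4n^4$, then $\Phi(v)\in t\Phi(M_T)$,
whence $v\in tM_T$.
\end{proof}

\subsection{Main results}
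As in \cite{SZ1}, define the Kazhdan--Lusztig polynomials by
\[
p_{\lambda\mu}(q)=\sum_i(-q)^i\,[H^i(\fn,L(\lambda)):L^0(\mu)],
\]
and let $a_{\lambda\mu}(q)$ be the entries of the inverse matrix. The
following are weakened forms, for $\fq(n)$, of the two statements
proposed there.

\begin{statement}\label{st1}
For each $\lambda\in\Lambda$ there is a regular $\gamma$ for which all
the Jantzen layers $M_i(\lambda)$ are semi-simple.
\end{statement}

\begin{statement}\label{st2}
For each $\lambda\in\Lambda$, some filtration of $M(\lambda)$ has
semi-simple layers $N_i$ with
$\sum_iq^i[N_i:L(\mu)]=a_{\lambda\mu}(q)$ for all $\mu$.
\end{statement}

Our main theorem will be proved in Section \ref{end}.

\begin{theorem}\label{main}
For every $n\ge22$ there is $\lambda\in\Lambda$ with $|\lambda|\le3n$ such
that
\[
\Ll(M(\lambda))>\frac{2^{\,n/14-3}}{n^3+1}.
\]
\end{theorem}

\begin{corollary}\label{cor}
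Let $\lambda$ be as in Theorem \ref{main}. For every regular $\gamma$,
some Jantzen layer satisfies
\[
\Ll(M_i(\lambda))>\frac{2^{\,n/14-3}}{(n^3+1)(4n^4+1)},
\]
and the right hand side exceeds $2^{n/15}$ for large $n$. Statements
\ref{st1} and \ref{st2} are both false for all $n\ge1100$.
\end{corollary}

\begin{proof}
The Loewy length of a filtered module is at most the sum of the Loewy
lengths of its layers. The inequality thus follows from Theorems
\ref{length} and \ref{main}. Its right hand side exceeds $1$ for
$n\ge1100$, so Statement \ref{st1} fails.

Every weight $\mu$ of an $i$-cochain of $\fn$ with values in $L(\lambda)$
satisfies $\hgt(\lambda-\mu)\ge i$. Hence
$\deg p_{\lambda\mu}\le\hgt(\lambda-\mu)$, and the same bound holds for
the inverse matrix. By Lemma \ref{size}, Statement \ref{st2} would give
$\Ll(M(\lambda))\le2n^3+1$. This contradicts Theorem \ref{main}.
\end{proof}

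\section{Tensor product algebras and sheaves}\label{algebras}

\subsection{Tensor product algebras of type $C$}
Label the nodes of the Dynkin diagram of $\mathfrak{sp}_{2k+2}$ by
$0,1,\dots,k$, with $0$ the long root. We recall Webster's algebra for
the $n$-th tensor power of the natural module \cite[Chapter 4]{We}.

Fix $\beta=(\beta_0,\dots,\beta_k)\in\Z_{\ge0}^{k+1}$. Consider words
$\bi$ containing $\beta_i$ copies of each \emph{black} letter $i\le k$
and $n$ copies of the \emph{red} letter $k+1$. The algebra
$\widetilde R_\beta$ is generated by idempotents $e(\bi)$, dots on black
strands, and crossings of two adjacent strands which are not both red.
The relations are the Khovanov--Lauda--Rouquier relations for the
polynomials
\begin{equation}\label{Q}
Q_{01}(\eta,\eta')=\pm(\eta-\eta'^{\,2}),\qquad
Q_{i,i+1}(\eta,\eta')=\pm(\eta-\eta')\quad(1\le i\le k),
\end{equation}
and $Q_{ij}=1$ for $|i-j|>1$, with dots on red strands set equal to zero.
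Since the diagram is a tree, the coefficients in \eqref{Q} can be changed
freely by rescaling the generators. The tensor product algebra $R_\beta$
is the quotient of $\widetilde R_\beta$ by the $e(\bi)$ whose first
letter is black.

We shall use the following result. It combines the categorification
theorem of Brundan and Davidson with the uniqueness theorem of Losev and
Webster.

\begin{theorem}[{\cite[\S\S3--4]{BD}, \cite[Theorem A]{LW}}]\label{BD}
Let $k\ge1$. For even $n$, the category $\cO$ has a Serre subquotient,
with simple objects the $L(\mu)$ such that $|\mu|\le k+\frac12$, which is
equivalent to the category of finite dimensional modules over
$\bigoplus_\beta R_\beta$. For odd $n$, the same holds for the Clifford
twist of $\cO$.
\end{theorem}

The objects of the Clifford twist are modules equipped with an odd
involution. Forgetting the involution does not change Loewy lengths.
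Indeed, the radical is stable under the involution, and averaging shows
that the two notions of semi-simplicity agree.

\subsection{Complex--quaternionic representations}
Let $\HH=\C\oplus\qj\C$ be the quaternions. Let $V_0$ be a right
$\HH$-vector space of dimension $\beta_0$, and let $V_i$ be a complex
vector space of dimension $\beta_i$ for $1\le i\le k$. Let $V_{k+1}=W$ be
a complex vector space of dimension $n$ with a fixed complete flag. Put
\[
E=\bigoplus_{i=1}^{k+1}\Hom_\C(V_i,V_{i-1}),\qquad
G=GL_\HH(V_0)\times\prod_{i=1}^kGL(V_i).
\]
A \emph{subrepresentation} of $\theta\in E$ is a family of subspaces
$N_i\subset V_i$ with $\theta(N_i)\subset N_{i-1}$, such that $N_0$ is an
$\HH$-subspace and $N_{k+1}$ belongs to the fixed flag of $W$.

For an increasing sequence $\Gamma$ of dimension vectors, let $X_\Gamma$
consist of the points $\theta\in E$ together with a flag of
subrepresentations with these dimension vectors. It is a complex vector
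bundle over a product of complex and quaternionic partial flag manifolds.
It is therefore an orientable manifold, and the projection
$\pi_\Gamma\colon X_\Gamma\to E$ is proper. Set
\[
K_\Gamma=R\pi_{\Gamma*}\C .
\]
We work in the bounded derived category of semi-algebraically
constructible sheaves of complex vector spaces. Its morphism spaces are
finite dimensional and it has the Krull--Schmidt property.

A word $\bi$ determines a type of complete flags
$V=N^0\supset N^1\supset\cdots$, in which $\ell_s=N^{s-1}/N^s$ is a line
at the vertex $i_s$. This line is quaternionic if $i_s=0$. We write
$X_\bi$ and $K_\bi$ for the corresponding objects, and put
\[
\cK=\bigoplus_\bi K_\bi,\qquad \cE=\Ext^*(\cK,\cK).
\]

\begin{proposition}\label{action}
\begin{enumerate}
\item There is a surjective algebra homomorphism
$\widetilde R_\beta\to\cE$.
\item Every $K_\Gamma$ is a direct summand of $\cK$.
\item If all the maps making up $\theta\in E$ are surjective, then
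$\widetilde R_\beta$ acts on the stalk $H^*(\cK_\theta)$ through
$R_\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We follow the argument of \cite{VV, R}. The algebra $\cE$ is the
convolution algebra $\bigoplus H^{BM}_*(X_\bi\times_EX_\bj)$, see
\cite[\S8.6]{CG}. Let $\TT$ be the diagonal compact torus of $G$, and let
$\cE_\TT$ be the $\TT$-equivariant version of $\cE$.

Every $X_\bi$ is a subbundle of $\cF\times E$, where $\cF$ is the product
of the complete flag manifolds of $V_0,\dots,V_k$. The $G$-orbits in
$\cF\times\cF$ are indexed by $w\in\prod_iS_{\beta_i}$, and each is a
bundle of even dimensional affine spaces over $\cF$. The part
$\mathrm{St}_w$ of $X_\bi\times_EX_\bj$ lying over an orbit is a complex
vector bundle on that orbit. Consequently $\cE_\TT$ is filtered with
pieces $H_\TT^*(\cF)[\mathrm{St}_w]$. It is free over
$H_\TT^*(\mathrm{pt})$ and specialises to $\cE$. The weights of $\TT$ on
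$E$ are nonzero, so $\TT$ has finitely many fixed points on each $X_\bi$.
By localisation, $\cE_\TT$ acts faithfully on
$\bigoplus_\bi H^*_\TT(X_\bi)$.

Send the dot on the $s$-th strand to $\eta_s=c_1(\ell_s)$ if $i_s\ne0$.
If $i_s=0$, then $\ell_s$ is a complex bundle of rank two with Chern
roots $\pm\omega_s$, and we take $\eta_s=-c_2(\ell_s)=\omega_s^2$. The
classes $\eta_s$ vanish on red strands and generate $H^*_\TT(X_\bi)$ over
$H^*_\TT(\mathrm{pt})$.

Suppose $i_s=i_{s+1}$ is black. Forgetting $N^s$ is then a bundle with
fibre $\C\PP^1$ or $\HH\PP^1$. The Euler class along the fibres is
$\pm(\eta_s-\eta_{s+1})$, the tangent weights in the quaternionic case
being $\omega_s\pm\omega_{s+1}$. Send the crossing to push-forward
followed by pull-back along this bundle. Up to sign, it acts on
polynomials in the dots by the divided difference operator.

Suppose $i_s\ne i_{s+1}$, and let $\bj$ be obtained by exchanging these
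letters. If they are not adjacent nodes, then $X_\bi=X_\bj$. Otherwise
one of $X_\bi$, $X_\bj$ is a subbundle of the other. The quotient is
$\Hom_\C(\ell',\ell)$, where $\ell$ and $\ell'$ are the two lines, at
vertices $i$ and $i+1$. Its Euler class is, up to sign, the polynomial
$Q_{i,i+1}$ of \eqref{Q} in the dots of these lines. Send the two
crossings to restriction and to the Gysin map.

With suitable signs, these are the operators of the polynomial
representation of $\widetilde R_\beta$ \cite[Chapter 4]{We}. By
faithfulness, the defining relations hold in $\cE_\TT$, and so in $\cE$.

For surjectivity, let $\psi_w$ be the image of a reduced diagram from
$\bj$ to $\bi$ which permutes strands with equal letters according to
$w$. It is supported over the closure of the orbit of $w$. The classes
$\psi_w$ and $[\mathrm{St}_w]$ have the same degree. Indeed, computing
dimensions at a $\TT$-fixed point expresses the degree of
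$[\mathrm{St}_w]$ as the sum, over the pairs of strands which cross, of
the degrees of the simple crossings. So the component of $\psi_w$ in the
piece indexed by $w$ is a scalar multiple of $[\mathrm{St}_w]$. The
scalar is nonzero, because the permutation $w$ occurs with nonzero
coefficient in the localised action of $\psi_w$, and does not occur in
the action of classes supported over smaller orbits. Since the dots
generate $H^*(\cF)$, the homomorphism is onto.

(2) A step $N\subset N'$ of a flag is refined canonically by enlarging
$N$ to $N'$ at the vertices $0,1,\dots,k+1$ in turn. Refining further to
complete flags gives an iterated bundle of projective spaces
$X_\bi\to X_\Gamma$. By the Leray--Hirsch theorem, $K_\Gamma$ is a summand
of $K_\bi$.

(3) No proper subrepresentation of $\theta$ contains $W$. So the fibre of
$X_\bi$ over $\theta$ is empty when the first letter of $\bi$ is black.
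\end{proof}

\section{Modules of exponential Loewy length}\label{tower}

\subsection{A transversal slice}
Fix $d\ge1$ and $n\ge14d+8$, and put $p=2d+4$ and $k=6d+7$. For
$0\le l\le d$ we introduce four symbols $u_l,x_l,y_l,z_l$, said to be of
\emph{level} $l$. Each symbol $v$ carries two integers $a(v)\le b(v)$ and
a vector space $V_v$:
\[
\begin{array}{c|cccc}
v&u_l&x_l&y_l&z_l\\ \hline
a(v)&0&2(d-l)+2&2(d-l)+3&p\\
b(v)&p+4l+3&p+4l+2&p+4l+1&p+4l\\
V_v&\HH^3&\C^2&\C^2&\C^4
\end{array}
\]
At level $0$ we make the exceptions $V_{x_0}=V_{y_0}=\C$ and
$V_{z_0}=\C^{n-14d-8}$. The complex dimensions then add up to $n$. All
the intervals $[a(v),b(v)]$ contain $p$. Those of a given level are
nested, and $b(v)$ increases with the level. Set
\[
V_i=\bigoplus_{a(v)\le i}V_v\quad(0\le i\le k+1),\qquad
W^b=\bigoplus_{b(v)\ge b}V_v\quad(p\le b\le k+1).
\]
Thus $V_0=V_1$ is quaternionic, and $V_i=W$ for $i\ge p$. This determines
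$\beta$. Choose the complete flag of $W$ so that it contains every $W^b$,
and let $P\subset GL(W)$ be the stabiliser of the $W^b$. Let
$\theta_0\in E$ consist of the projections $V_i\to V_{i-1}$.

Define subspaces $Z_{wv}\subset E$ as follows.
\begin{itemize}
\item If $a(w)<a(v)$ and $b(w)<b(v)$, then $Z_{wv}=\Hom_\C(V_v,V_w)$,
regarded as a space of maps $V_{a(v)}\to V_{a(v)-1}$.
\item If $v=u_l$ and $w=u_m$ with $m<l$, then $Z_{wv}$ consists of the
$\C$-linear maps $V_v\to V_w$ which anticommute with right multiplication
by $\qj$, regarded as maps $V_1\to V_0$.
\item In all other cases $Z_{wv}=0$.
\end{itemize}
Let $Z=\bigoplus Z_{wv}$. We embed $Z$ in $E$ by
$\xi\mapsto\theta_\xi=\theta_0+\xi$. Every component $\xi_{wv}$ strictly
lowers the level. Moreover,
\begin{equation}\label{nolink}
Z_{wv}=0\quad\text{for }v\in\{x_l,y_l\},\ w\in\{x_{l-1},y_{l-1}\}.
\end{equation}

\begin{lemma}\label{transverse}
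The subspace $Z$ is transverse to all orbits of $G\times P$ in $E$.
\end{lemma}

\begin{proof}
The tangent space to the orbit of $\theta_0$ consists of the families
$(\phi_{i-1}\theta_0-\theta_0\phi_i)_i$, with $\phi$ in the Lie algebra of
$G\times P$. Consider the components which map $V_v$ to $V_w$.

If $a(w)\ge a(v)$ and $a(w)>0$, then $\phi_{a(w)},\dots,\phi_k$ produce
all such components. Otherwise put $i_0=\max(a(v),1)$. Using
$\phi_{i_0},\dots,\phi_k$, we can move any such component onto the arrow
$V_{i_0}\to V_{i_0-1}$. There it may still be changed by $\phi_{k+1}$,
which is arbitrary if $b(w)\ge b(v)$ and zero otherwise. If
$a(v)=a(w)=0$, it may also be changed by the $\HH$-linear map $\phi_0$.
In every case $Z_{wv}$ is a complement to the tangent space.

This proves transversality at $\theta_0$, hence near $\theta_0$. The
one-parameter subgroup acting on $V_v$ by $s^{-b(v)}$, $s>0$, preserves
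$Z$ and contracts it to $\theta_0$. So transversality holds everywhere
on $Z$.
\end{proof}

\subsection{The tower}
Given subspaces $U_v\subset V_v$, quaternionic when $v=u_l$, define
$N(U)$ by
\[
N(U)_i=\bigoplus_{a(v)\le i\le b(v)}U_v .
\]
It is a subrepresentation of $\theta_\xi$ if and only if
\begin{equation}\label{stable}
\xi_{wv}(U_v)\subset U_w\quad\text{for all }v,w.
\end{equation}
For $1\le l\le d$ we consider three types of families $U$.
\begin{itemize}
\item[$C_l$:] $U_v=V_v$ at levels $\ge l$, and $U_v=0$ at lower levels.
\item[$A_l$:] as $C_l$, except that $U_v$ is a hyperplane for
$v=x_l,y_l,z_l$.
\item[$B_l$:] as $C_l$, except that $U_v$ is a line for
$v=u_{l-1},x_{l-1},y_{l-1}$. The first of these lines is quaternionic.
\end{itemize}
For $p\le b\le k+1$, let $D_b$ have components $V_i$ for $i\le p$ and
$W^{\min(i,b)}$ for $i\ge p$. It is a subrepresentation of every
$\theta_\xi$. We use the symbols $A_l,B_l,C_l,D_b$ also for the
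corresponding dimension vectors. Let $\Gamma_l$ be the sequence
\[
C_d,\dots,C_{l+1},\ A_l,B_l,\ A_{l-1},B_{l-1},\ \dots,\ A_1,B_1,\
D_{k+1},\dots,D_p,
\]
and let $\Gamma_l'$ be obtained from it by inserting $C_l$ between $A_l$
and $B_l$. Then $\Gamma'_l$ refines $\Gamma_l$, and it refines
$\Gamma_{l-1}$ if $l\ge2$.

\begin{lemma}\label{split}
Let $\xi\in Z$. In a flag of subrepresentations of $\theta_\xi$ of type
$\Gamma_l$ or $\Gamma'_l$, the terms of dimension $D_b$ are equal to
$D_b$. Every other term is $N(U)$ for a family $U$ of the corresponding
type.
\end{lemma}

We postpone the proof to Section \ref{technical}. Write $K_l=K_{\Gamma_l}$,
and let $X_l$ and $X'_l$ be the preimages of $Z$ in $X_{\Gamma_l}$ and
$X_{\Gamma'_l}$. We now describe these spaces.

Let
\[
Y_m=\C\PP^1\times\C\PP^1\times\C\PP^3\times\HH\PP^2
\]
parametrise hyperplanes $S_v\subset V_v$ for $v=x_m,y_m,z_m$, together
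with a quaternionic line $S_{u_{m-1}}\subset V_{u_{m-1}}$. Write
$Q_v=V_v/S_v$ for the three quotient lines, and put $S_v=V_v$ for
$v=x_0,y_0$. For $m\ge2$, the inclusion of the term $B_m$ in the term
$A_{m-1}$ forces the two terms to use the same lines in $V_{x_{m-1}}$ and
$V_{y_{m-1}}$. So the flags in Lemma \ref{split} are parametrised by
$Y_1\times\dots\times Y_l$.

Now apply \eqref{stable}. Let $v$ have level $m$. Stability of the term
$C_m$ means that all such $\xi_{wv}$ vanish, as far as this $v$ is
concerned. Stability of $A_m$ requires $\xi_{wv}$ to vanish on the
subspace $U_v$ of $A_m$. Stability of $B_m$ requires its image to lie in
the subspace $U_w$ of $B_m$. Conversely, these two requirements imply
$\xi_{wv}(U_v)\subset U_w$ for every term which is contained in $A_m$ or
contains $B_m$. In view of \eqref{nolink}, the only components which
survive them belong to the five pairs
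\[
(v,w)=(z_m,x_{m-1}),\ (z_m,y_{m-1}),\ (z_m,u_{m-1}),\ (x_m,u_{m-1}),\
(y_m,u_{m-1}).
\]
We call these the \emph{edges} of level $m$. The component of an edge
$(v,w)$ is an arbitrary element of $\Hom_\C(Q_v,S_w)$. Let $\cN_m$ be the
direct sum of these five vector bundles. We have shown that
\begin{equation}\label{bundles}
\begin{aligned}
X_l&=\text{total space of }\cN_1\oplus\dots\oplus\cN_l
\text{ over }Y_1\times\dots\times Y_l,\\
X'_l&=\text{total space of }\cN_1\oplus\dots\oplus\cN_{l-1}
\text{ over }Y_1\times\dots\times Y_l.
\end{aligned}
\end{equation}

We use the symbols also for cohomology classes. Put $v=c_1(Q_v)$ for
$v=x_m,y_m,z_m$ with $m\ge1$, and put $u_{m-1}=-c_2(S_{u_{m-1}})$ and
$x_0=y_0=0$. Then
\begin{equation}\label{relations}
x_m^2=y_m^2=z_m^4=u_{m-1}^3=0 .
\end{equation}
Up to sign, the Euler classes of the five edges of level $m$ are
\begin{equation}\label{euler}
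z_m+x_{m-1},\quad z_m+y_{m-1},\quad z_m^2-u_{m-1},\quad
x_m^2-u_{m-1},\quad y_m^2-u_{m-1}.
\end{equation}

\subsection{Indecomposability}

\begin{lemma}\label{indecomposable}
The complex $K_d|_Z$ is indecomposable.
\end{lemma}

\begin{proof}
By base change, $K=K_d|_Z$ is the direct image of the constant sheaf
under $\pi\colon X_d\to Z$. Let $\xi$ be in the image of $\pi$. Call an
edge $(v,w)$ \emph{active} if $\xi_{wv}\ne0$. Call a symbol \emph{fixed}
if it lies on an active edge, and \emph{free} otherwise.

An active edge $(v,w)$ determines $S_v$ as the kernel of $\xi_{wv}$. It
determines $S_w$ as the complex or quaternionic span of the image. So the
class of each fixed symbol restricts to zero on the fibre
$F=\pi^{-1}(\xi)$.

Let $e$ be the product of the Euler classes of the inactive edges. We
claim that $e|_F=0$ if some edge is inactive. If all of
$x_m,y_m,z_m,u_{m-1}$ are fixed for $1\le m\le d$, then $F$ is a point
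and the claim is clear. Otherwise take the least $m$ for which one of
them is free. Then $x_{m-1}=y_{m-1}=0$ on $F$. We drop the subscripts and
use \eqref{relations} and \eqref{euler}.
\begin{itemize}
\item Suppose $u$ is free. Its three edges are inactive and contribute
$(z^2-u)u^2=z^2u^2$. If $z$ is fixed, this vanishes on $F$. If $z$ is
free, its two other edges contribute a further factor $z^2$, and $z^4=0$.
\item Suppose $u$ is fixed and $z$ is free. The three edges at $z$
contribute $z^4=0$.
\item Suppose $u$ is fixed and $x$ or $y$ is free. The edge joining this
symbol to $u$ contributes $x^2=0$ or $y^2=0$.
\end{itemize}
This proves the claim.

Let $K'$ be a nonzero direct summand of $K$. Among the points with
$K'_\xi\ne0$, choose one whose set $\Sigma$ of active edges is maximal.
Let $\Omega\subset Z$ be the open set where the components of the edges
in $\Sigma$ are nonzero. Let $i\colon\Omega'\to\Omega$ be the closed
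subset where the components of all other edges vanish. By maximality,
$K'|_\Omega$ is supported on $\Omega'$. The natural map $i^!K'\to i^*K'$
is therefore an isomorphism.

On the other hand, \eqref{bundles} shows that $\pi^{-1}(\Omega')$ is a
closed submanifold of $\pi^{-1}(\Omega)$ whose normal bundle is the sum
of the bundles of the inactive edges. By base change, the map
$i^!K\to i^*K$ acts on the stalk at $\xi$ as multiplication by $e$ on
$H^*(F)$. If some edge were inactive, this map would be zero by the
claim, and then $K'_\xi=0$. So every edge is active at $\xi$.

Thus every nonzero summand of $K$ has nonzero restriction to the part of
$\pi(X_d)$ where all edges are active. That part is connected, and $\pi$
is a homeomorphism over it. The restriction of $K$ to it is the constant
sheaf of rank one, which is indecomposable. Hence $K$ is indecomposable.
\end{proof}

\subsection{The doubling relation}
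On $X_{\Gamma_l}$, consider the quotient of the tautological terms $B_l$
and $A_l$ at the vertex $b(y_l)$. Let $\sigma_l\in\Ext^2(K_l,K_l)$ be
multiplication by the first Chern class of this bundle. On $X_l$ the
bundle is $Q_{x_l}\oplus Q_{y_l}$, so $\sigma_l|_Z$ is multiplication by
$x_l+y_l$.

For $l\ge2$, forgetting terms of a flag gives proper maps of oriented
manifolds over $E$,
\[
X_{\Gamma_{l-1}}\xleftarrow{\ r\ }X_{\Gamma'_l}
\xrightarrow{\ s\ }X_{\Gamma_l}.
\]
Pull-back and Gysin maps define
\[
f_l=s_!\,r^*\in\Ext^*(K_{l-1},K_l),\qquad
g_l=r_!\,s^*\in\Ext^*(K_l,K_{l-1}).
\]

\begin{lemma}\label{doubling}
For $2\le l\le d$ we have
$(g_l\,\sigma_l^2\,f_l)|_Z=\pm2\,\sigma_{l-1}|_Z$.
\end{lemma}

\begin{proof}
The only members of the flag of $W$ which occur in the three flag types
are the $W^b$. So the three manifolds map $G\times P$-equivariantly to
$E$, and by Lemma \ref{transverse} these maps are transverse to $Z$.
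Consequently the Gysin maps restrict to the Gysin maps of
$X_{l-1}\leftarrow X_l'\to X_l$.

By \eqref{bundles}, the first of these maps is the projection of
$X'_l=X_{l-1}\times Y_l$. The second is a closed embedding with normal
bundle $\cN_l$. Therefore $(g_l\sigma_l^2f_l)|_Z$ is multiplication by
$\pm\int_{Y_l}(x_l+y_l)^2e(\cN_l)$. By \eqref{relations} and
\eqref{euler}, we have $(x_l+y_l)^2=2x_ly_l$ and
\[
\begin{aligned}
\pm e(\cN_l)&=u_{l-1}^2\,z_l^2\,(z_l+x_{l-1})(z_l+y_{l-1})\\
&=u_{l-1}^2\big(z_l^3(x_{l-1}+y_{l-1})+z_l^2x_{l-1}y_{l-1}\big).
\end{aligned}
\]
The top class of $Y_l$ is $\pm x_ly_lz_l^3u_{l-1}^2$. So the integral is
$\pm2(x_{l-1}+y_{l-1})$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{end}

\begin{theorem}\label{webster}
The $R_\beta$-module $\mathcal M=H^*(\cK_{\theta_0})$ has Loewy length
greater than $2^{d-1}$.
\end{theorem}

\begin{proof}
By Proposition \ref{action}, $\mathcal M$ is an $R_\beta$-module whose
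submodules are exactly its $\cE$-submodules. Realise each $K_l$ as a
summand of $\cK$, so that $\sigma_l$, $f_l$, $g_l$ become elements of
$\cE$. The action of $\cE$ on $\mathcal M$ factors through the
restriction homomorphism
\[
\cE\longrightarrow\cE_Z=\Ext^*(\cK|_Z,\cK|_Z).
\]

By Lemma \ref{indecomposable}, the finite dimensional graded algebra
$\Ext^*(K_d|_Z,K_d|_Z)$ is local in degree zero. Its Jacobson radical is
graded. The semi-simple quotient is also local in degree zero, so it is
$\C$. Thus $\sigma_d|_Z$ lies in the radical of this algebra, and hence in
the radical of $\cE_Z$.

Let $I\subset\cE$ be the two-sided ideal generated by $\sigma_d$. We have
just seen that $I$ acts nilpotently on $\mathcal M$, so it annihilates
every composition factor. By Lemma \ref{doubling} and descending
induction on $l$, the element $\sigma_l|_Z$ lies in the image of
$I^{2^{d-l}}$. But $\sigma_1$ acts on the summand $H^*(Y_1)$ of
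$\mathcal M$ as multiplication by $x_1+y_1\ne0$. Hence
$I^{2^{d-1}}\mathcal M\ne0$. A filtration of $\mathcal M$ with
semi-simple layers must therefore have more than $2^{d-1}$ of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $d=\lfloor(n-8)/14\rfloor$. Then $d-1\ge n/14-3$ and
$k+\frac12\le n$. By Theorems \ref{BD} and \ref{webster}, the subquotient
in Theorem \ref{BD} contains an object of Loewy length greater than
$2^{d-1}$. Lift it to $\cO$, forgetting the involution if $n$ is odd.
The sum of the images of all maps from the $P(\mu)$ with
$|\mu|\le k+\frac12$ into this lift has the same image in the
subquotient. A Serre quotient functor does not increase Loewy lengths.
So $\Ll(P(\mu))>2^{d-1}$ for some $\mu$ with $|\mu|\le n$.

By Lemma \ref{size}, every $M(\lambda)$ in a Verma filtration of $P(\mu)$
has $|\lambda|\le3n$, and so $0\le\hgt(\lambda-\mu)\le n^3$. We may order
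the filtration by height, and Verma modules of equal height have no
extensions. Thus $P(\mu)$ has a filtration with at most $n^3+1$ layers,
each a direct sum of such Verma modules. One of these Verma modules has
Loewy length greater than $2^{d-1}/(n^3+1)$.
\end{proof}

\begin{remark}
No attempt has been made to optimise the constants. We do not know the
least $n$ for which Statement \ref{st1} fails. The argument concerns
half-integral weights and does not treat the integral blocks.
\end{remark}

\section{Proof of Lemma \ref{split}}\label{technical}

Fix $\xi\in Z$ and a flag as in the lemma. For $i\ge p$, the map
$V_{i+1}\to V_i$ in $\theta_\xi$ is the identity of $W$. All dimensions
below are complex.

\subsection{The terms $D_b$}
Let $N^{(b)}$ be the term of dimension $D_b$. Its component at $k+1$ is
$W^b$, so $N^{(b)}_i\supset W^b$ for all $i\ge p$. For $i\ge b$, equality
holds by dimension. For $p\le i<b$ we have
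$N^{(b)}_i\subset N^{(i)}_i=W^i$, and again equality holds by dimension.
For $i\le p$ the component is all of $V_i$. Thus $N^{(b)}=D_b$.

\subsection{The other terms at the vertices $i\ge p$}
Let $N$ be any other term. It is contained in $D_{k+1}$, so
$N_i\subset W^i$ for $i\ge p$, and these spaces decrease as $i$ grows.
There is a level $m$ such that the type of $N$ prescribes $U_v=V_v$ above
level $m$, and $U_v=0$ below level $m$. At level $m$ it prescribes only
the dimensions of the $U_v$.

Let $F=W^{p+4m+4}$, which is the sum of the $V_v$ above level $m$.
Comparing dimensions gives $N_{p+4m+4}=F$ and $N_{p+4m}=N_p$. Hence
$N_p=F\oplus N'$, where $N'$ lies in the sum of the $V_v$ of level $m$.

Let $v$ be one of $u_m,x_m,y_m$. Among the symbols $w$ of level $m$, the
conditions $b(w)\ge b(v)$ and $a(w)\le a(v)$ are equivalent. Let $I_v$ be
the sum of the spaces $V_w$ satisfying them, and let $\pr_v$ be the
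projection onto $I_v$. Let $c_v$ be the sum of the prescribed dimensions
of the corresponding $U_w$. Looking at $N_{b(v)}\subset N_p$, we find
\[
\dim(N'\cap I_v)\ge c_v .
\]

Now put $i=\max(a(v),1)$. The composite $V_p\to V_i$ in $\theta_\xi$ is
the projection plus terms which lower the level. The image of $N_p$
therefore has dimension at least $\dim(F\cap V_i)+\dim\pr_vN'$. It lies
in $N_i$, which has dimension $\dim(F\cap V_i)+c_v$. So
\[
\dim\pr_vN'\le c_v .
\]

It follows that $\pr_vN'=N'\cap I_v$, and that this space has dimension
$c_v$. Being stable under the three projections, $N'$ is a direct sum of
complex subspaces $U_w\subset V_w$ of the prescribed dimensions. With
this family $U$ we have $N_i=N(U)_i$ for all $i\ge p$.

\subsection{The vertices $i<p$}
For $1\le i<p$, the map $V_{i+1}\to V_i$ in $\theta_\xi$ restricts to the
identity on the summand $V_i$. So $N_{i+1}=N(U)_{i+1}$ implies
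$N_i\supset N(U)_i$, and equality holds by dimension. By descending
induction, $N_i=N(U)_i$ for all $i\ge1$.

Finally, $V_1=V_0$, and the last map of $\theta_\xi$ is $1+\xi'$, where
$\xi'$ lowers the level and anticommutes with $\qj$. By dimension,
$N_0=(1+\xi')N_1$. The associated graded of the quaternionic subspace
$N_0$ for the filtration by levels is $N_1$. So $N_1$ is quaternionic,
and hence so is $U_{u_m}$. For $q\in N_1$ we then have
\[
2\,\xi'(q)\,\qj=\big(q+\xi'(q)\big)\qj-\big(q\qj+\xi'(q\qj)\big)\in N_0 .
\]
Thus $\xi'(q)\in N_0$, and so $q\in N_0$. Therefore $N_0=N_1$ and
$N=N(U)$. This completes the proof of Lemma \ref{split}. \qed

\end{document}
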